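\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{claim}{Claim}
\newtheorem*{theoremtemplate}{Theorem Template}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\AA}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Kbar}{{\overline K}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Rcal}{\mathcal{R}}
\newcommand{\gd}{\mathfrak{d}}
\newcommand{\bfx}{{\boldsymbol x}}
\newcommand{\bfy}{{\boldsymbol y}}
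\newcommand{\bfj}{{\boldsymbol j}}
\newcommand{\bfl}{{\boldsymbol l}}
\newcommand{\hhat}{{\hat h}}
\newcommand{\hF}{h_F^+}
\newcommand{\e}{\epsilon}
\newcommand{\f}{\varphi}
\newcommand{\den}{\operatorname{den}}
\newcommand{\rank}{\operatorname{rank}}
\renewcommand{\setminus}{\smallsetminus}
\newcommand{\Step}[2]{\par\smallskip\noindent\textbf{Step #1. #2.}\enspace}

\begin{document}

\title{The Number of Integral Points on an Abelian Variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the number of $S$-integral points on the complement of an
ample divisor~$D$ in an abelian variety~$A$ over a number field. If~$A$
geometrically contains no elliptic curve, the bound is~$c^{\,r+\#S}$,
where~$r$ is the Mordell--Weil rank and~$c$ depends only on the
dimension of~$A$ and the degree of~$D$. This is the higher dimensional
analogue of Lang's conjecture on integral points of elliptic curves,
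and it is unconditional. For arbitrary~$A$, the same bound holds after
adding to~$S$ the places at which an elliptic factor has non-integral
$j$-invariant.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article is about counting the integral points on the complement of
an ample divisor in an abelian variety. There are finitely many, by
Siegel's theorem in dimension one and by Faltings's theorem~\cite{Fal}
in general. One would like a bound that does not change as the abelian
variety moves in moduli. The expected shape is as follows.

\begin{theoremtemplate}[Quantitative Siegel Theorem]
Let~$D$ be an ample divisor on an abelian variety~$A/K$. On a minimal
model,
\[
\#\{\text{$S$-integral points of $A\setminus D$}\}
\le c^{\,\rank A(K)+\#S},
\]
with a constant~$c$ that is independent of the height of~$A$ and of its
places of bad reduction.
\end{theoremtemplate}

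Some minimality is needed, since rescaling affine coordinates makes any
finite set of points integral. We use the N\'eron model. Let~$K$ be a
number field, let~$S$ be a finite set of places containing the
archimedean ones, let~$A/K$ be an abelian variety of dimension~$g$, and
let~$D$ be an effective ample divisor on~$A$ defined over~$K$.
Let~$\Dcal$ be the closure of~$D$ in the N\'eron model. A
point~$P\in A(K)$ not on~$D$ extends to a section, which pulls~$\Dcal$
back to an ideal~$\gd(P)\subset\Ocal_K$, the \emph{denominator}
of~$P$. We set
\[
\den_S(P)=\frac1{[K:\QQ]}\log\operatorname{Norm}
\bigl(\text{prime-to-$S$ part of $\gd(P)$}\bigr),
\]
and call~$P$ \emph{$S$-integral} if~$\den_S(P)=0$. For a minimal
Weierstrass equation and~$D=(O)$, this is the usual notion.

Let~$S_A$ be the set of finite places of~$K$ above which some elliptic
curve contained in~$A_\Kbar$ has non-integral $j$-invariant. It is a
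subset of the places of bad reduction. Our main result is the
following.

\begin{theorem}\label{thm:main}
For all~$g,\Delta\ge1$ there is a constant~$c=c(g,\Delta)$ with the
following property. Let~$K,S,A,D$ be as above, with~$D^g\le\Delta$, and
let~$\Gamma\subset A(K)$ be a subgroup of rank~$r$. Then
\[
\#\{P\in\Gamma : \text{$P$ is $S$-integral}\}\le c^{\,r+\#(S\cup S_A)}.
\]
\end{theorem}

\begin{corollary}\label{cor:main}
Suppose that~$A_\Kbar$ contains no elliptic curve, for example that~$A$
is geometrically simple and~$g\ge2$. Then~$A\setminus D$ has at most
\[
c(g,\Delta)^{\,\rank A(K)+\#S}
\]
$S$-integral points, and at most~$c(g,\Delta)^{\#S}$ of them are
torsion points.
\end{corollary}

We deduce Theorem~\ref{thm:main} from a lower bound for denominators.
Let~$\hhat$ be the canonical height attached to~$3D$, with the additive
constant chosen so that its minimum on~$A(\Kbar)$ is~$0$.
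Let~$\hF(A)$ be the maximum of~$1$ and the stable Faltings height.

\begin{theorem}\label{thm:den}
There are constants~$\e,c>0$, depending only on~$g$ and~$\Delta$, such
that in the setting of Theorem~$\ref{thm:main}$, the
points~$P\in\Gamma\setminus D$ with
\[
\den_S(P)\le\e\bigl(\hhat(P)+\hF(A)\bigr)
\]
lie in at most~$c^{\,r+\#(S\cup S_A)}$ translates of proper abelian
subvarieties of~$A$. These are defined over~$K$ and have degree at
most~$c$.
\end{theorem}

For elliptic curves, the template is a conjecture of
Lang~\cite[p.~140]{Lang}, with~$c$ depending on~$K$.
Silverman~\cite{SilQ} proved it when~$j$ is non-integral at boundedly
many places, and Hindry and Silverman~\cite{HS} proved it when the
Szpiro ratio is bounded; see also~\cite{Amo,CLT}. The local heights in
families of~\cite{SilD}, and the uniform inverse function theorem as
corrected by Matsuzawa and Silverman~\cite{MS}, are the tools
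behind~\cite{SilQ}. In higher dimension, Abramovich and
Matsuki~\cite{AM} bounded the stably integral points on principally
polarized surfaces, assuming the Lang--Vojta conjecture. For rational
points on closed subvarieties, the analogous bound is the uniform
Mordell--Lang theorem of Dimitrov, Gao, Ge, Habegger and
K\"uhne~\cite{DGH,GGK,Kuh}, which builds on work of
R\'emond~\cite{RemD,RemV}. For~$g\ge2$ we know of no earlier
unconditional bound for integral points of the form given in
Corollary~\ref{cor:main}.

The method of~\cite{SilQ,HS} bounds the number of \emph{all} rational
points of small height. For~$g\ge2$ this is essentially the
Lang--Silverman conjecture together with uniform boundedness of
torsion, and both are open over number fields; see~\cite{GG}. We do not
bound the number of small points. We show instead that few of them can
be integral, because an ample divisor with no elliptic component has
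large height. That the height of a divisor obstructs the integrality of
torsion points is the idea behind Ih's conjecture; see~\cite{BIR,dJLS}.
De Jong, Laga and Shokrieh~\cite{dJLaS} have already used the gap
principle of~\cite{GGK} to bound this height from below.

\begin{remark}
We do not prove Lang's original conjecture. The origin of an elliptic
curve has height zero, and this is why~$S_A$ appears. Removing~$S_A$
when~$g=1$ would in particular reprove the uniform boundedness of
torsion on elliptic curves~\cite{Mer}. We also do not make~$c$
explicit.
\end{remark}

The proof has the following parts.
\begin{itemize}
\item
Compare denominators with the local heights of a projective embedding,
and show that a few rational points determine an embedding of
controlled height. See Section~\ref{sec:den}.
\item
Prove a uniform quantitative form of Faltings's approximation theorem,
which handles the points of large height. See Section~\ref{sec:large}.
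\item
Show that the integral points in a small ball lie on a divisor of
bounded degree, unless~$D$ has small height as seen from the center of
the ball. This is the main new step. See Section~\ref{sec:small}.
\item
Bound the height of~$D$ from below, and treat elliptic components
separately. See Section~\ref{sec:height}.
\item
Combine these results. See Section~\ref{sec:proof}.
\end{itemize}

\section{Notation and Terminology}\label{sec:notation}

The following conventions hold throughout.
\begin{itemize}
\item
The data~$K,S,A,D,\Gamma,r,g,\Delta$ are as in Theorem~\ref{thm:main}.
Subvarieties and irreducible components are taken over~$\Kbar$.
\item
A quantity is \emph{bounded} if it is bounded in terms of~$g$,~$\Delta$
and the parameters fixed in the statement being proved. The same goes
for the constants in~$\ll$ and~$O(\cdot)$, and for~$c$, whose value may
change. These never depend on~$K,S,A,D$ or~$\Gamma$.
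\item
We write~$M(\Kbar)$ for the absolute values on~$\Kbar$ that extend the
standard ones on~$\QQ$, and~$\CC_v$ for the completion at~$v$. If a
function~$\phi$ on~$M(\Kbar)$ factors through a finitely supported
function on the places of a number field~$F$, we put
\[
\int\phi=\sum_{v\in M_F}n_v\phi(v),\qquad
n_v=\frac{[F_v:\QQ_v]}{[F:\QQ]}.
\]
An \emph{$M$-constant} is a non-negative function of this kind.
\item
For a vector or a polynomial,~$|\cdot|_v$ is the maximum over the
coordinates or coefficients. The height of a projective point
is~$h(x)=\int\log|x|_v$, and the height of a tuple~$u$ of numbers or
polynomials is~$h(1:u)$ unless it is called projective. The
height~$h(X)$ of a projective variety is~$1$ plus the projective height
of its Chow form.
\end{itemize}

\subsection{Constructions of bounded degree}

All of our uniform estimates come from the following standard fact.

\begin{lemma}\label{lem:elim}
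Let~$Z\subset\AA^a\times\AA^b$ be a constructible set
over~$\overline\QQ$. There is a constant~$C$ such that every non-empty
fiber~$Z_t$ contains a point~$u$ with~$h(u)\le C(h(t)+1)$. If~$Z_t$ is
finite, this holds for all of its points.
\end{lemma}

\begin{proof}
By noetherian induction, we may let~$t$ vary in a dense open subset of
an irreducible variety dominated by~$Z$. After shrinking this
subset,~$Z$ contains a variety that is finite and surjective over it.
The coordinates of~$u$ then satisfy monic equations whose coefficients
are fixed rational functions of~$t$. For the last assertion, apply this
to the set of tuples that list a finite fiber.
\end{proof}

By Chevalley's theorem, a first-order condition on points, on
polynomials of bounded degree and on Chow forms of bounded degree is
constructible. So if some data have height at most~$H\ge1$, and an
auxiliary object of bounded degree with a given first-order property
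exists, then there is one of height~$\ll H$. This applies to components
of intersections, to images, to linear projections, and to the
identities furnished by the effective Nullstellensatz. The last of
these gives the next lemma, which is a form of the calculus of local
heights in families from~\cite{SilD}.

\begin{lemma}\label{lem:null}
Let~$X\subset\PP^n$ have bounded degree, and let~$F=(F_i)$ be a bounded
number of forms of the same bounded degree~$\nu$ with no common zero
on~$X$. If~$X$ and~$F$ have height~$\ll H$, then there is an
$M$-constant~$\gamma$ with~$\int\gamma\ll H$ such that
\[
\bigl|\log|F(x)|_v-\nu\log|x|_v\bigr|\le\gamma(v)
\quad\text{for all~$v$ and all~$x\in X(\CC_v)$.}
\]
\end{lemma}

\begin{proof}
On~$X$ there are identities~$x_l^N=\sum_iG_{li}F_i$ with~$N$ bounded,
and the~$G_{li}$ may be chosen of height~$\ll H$.
\end{proof}

\subsection{Embeddings and canonical heights}

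Let~$L=\Ocal_A(3D)$. It is very ample and normally
generated~\cite{Koi}. Degrees are taken with respect to~$L$, and we
put~$n+1=h^0(L)=L^g/g!$.

\begin{definition}
A basis~$\bfx=(x_0,\dots,x_n)$ of~$H^0(A_\Kbar,L)$ embeds~$A$
in~$\PP^n$. We write~$H(\bfx)$ for the height of the image
and~$h_\bfx$ for the resulting height on~$A(\Kbar)$. The basis is
\emph{adapted} if~$x_0$ has divisor~$3D$. In that case we put
\[
\lambda(P;v)=\log\max_{0\le l\le n}\bigl|x_l(P)/x_0(P)\bigr|_v\ge0
\quad\text{for~$P\notin D$,}
\]
so that~$\int\lambda(P;v)=h_\bfx(P)$. We let~$h(A,D)$ be the infimum
of~$H(\bfx)$ over the adapted bases.
\end{definition}

Let~$\|z\|^2$ be the quadratic part of the canonical height of~$L$.
There is a point~$o\in A(\Kbar)$ about which~$L$ is symmetric. It is
unique up to torsion, and~$\hhat(P)=\|P-o\|^2$.

\begin{lemma}\label{lem:canonical}
Let~$\bfx$ be a basis and let~$H=H(\bfx)$. For a suitable choice
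of~$o$, taken as the origin, the following hold.
\begin{enumerate}
\item[(a)]
The products~$x_k(P+Q)x_l(P-Q)$ are given by forms~$G_{kl}(P,Q)$ of
bidegree~$(2,2)$ and height~$\ll H$.
\item[(b)]
For a suitable rigidification of~$L$, the canonical metrics satisfy
$\bigl|\log\max_l\|x_l\|_v\bigr|\le\gamma(v)$ on~$A(\CC_v)$, where
$\gamma$ is an $M$-constant with~$\int\gamma\ll H$.
\item[(c)]
$h_\bfx(P)=\hhat(P)+O(H)$ for all~$P\in A(\Kbar)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Forms as in~(a) exist by the theorem of the cube and normal generation.
Consider the condition that forms~$G_{kl}$ of bidegree~$(2,2)$ have no
common zero on~$A\times A$ and give, through the Segre embedding, the
addition and subtraction of some group law on~$A$. It is first-order,
so it has a solution of height~$\ll H$. The group law is a translate of
the given one, and setting~$P$ equal to its origin shows that~$L$ is
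symmetric. This proves~(a). For fixed~$l$ with~$x_l(o)\ne0$, the
quartic forms~$G_{kl}(P,P)$ represent doubling and have no common zero.
Lemma~\ref{lem:null} and Tate's telescoping sum now give~(b), and
hence~(c).
\end{proof}

\begin{lemma}\label{lem:faltings}
Every basis satisfies~$\hF(A)\ll H(\bfx)$, and some basis, not
necessarily adapted, satisfies~$H(\bfx)\ll\hF(A)$.
\end{lemma}

\begin{proof}
With origin~$o$, the bundle~$L$ is symmetric, and it is the pullback of
a principal polarization by an isogeny of bounded
degree~\cite[\S23]{MumAV}. With a level structure added, such data are
parametrized by a variety that carries a universal family and is
quasi-finite over the moduli space of principally polarized abelian
varieties. By Faltings's comparison of heights \cite[V.4.5]{FC}, the
corresponding point~$t$ satisfies~$h(t)+1\gg\ll\hF(A)$. Trivializing
the direct image of the universal bundle on the strata of a
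stratification gives the second assertion. For the first, apply
Lemma~\ref{lem:elim} to the condition that the embedded variety~$A$ is
projectively equivalent to the fiber at~$t$.
\end{proof}

\subsection{Three quoted theorems}

The first two results below are Theorems~1.1 and~1.2 of~\cite{GGK}.
The second is stated there for the complement of the Ueno locus, which
is open and dense when the stabilizer is finite.

\begin{theorem}[Gao--Ge--K\"uhne]\label{thm:GGK}
Let~$X$ be an irreducible subvariety of an abelian
variety~$A'/\overline\QQ$ with an ample bundle~$L'$. There are
constants~$c_1,c_2>0$, depending only on~$\dim A'$ and~$\deg_{L'}X$,
such that\textup:
\begin{enumerate}
\item[(a)]
The intersection of~$X$ with a subgroup of rank~$r$ is covered by at
most~$c_1^{1+r}$ translates of abelian subvarieties, each translate
contained in~$X$.
\item[(b)]
If~$X$ has finite stabilizer and~$X-X$ generates~$A'$, then the points
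of~$X$ with~$\hhat_{L'\otimes[-1]^*L'}\le c_2\hF(A')$ are not Zariski
dense in~$X$.
\end{enumerate}
\end{theorem}

The third is Faltings's product theorem~\cite{Fal}, in the form given
by Evertse~\cite[\S1, Corollary]{Eve}. The \emph{index} of a function
at a point of a product, with respect to weights~$(\delta_i)$, is the
least value of~$\sum_i|\alpha_i|/\delta_i$ over its non-zero Taylor
coefficients. Here~$\alpha_i$ is the multi-index for the $i$th factor.

\begin{theorem}[Product theorem]\label{thm:product}
Given~$d_1,\dots,d_m\ge1$ and~$\sigma>0$, there is a constant~$C$ with
the following property. Let~$G\ne0$ be a form
on~$\PP^{d_1}\times\dots\times\PP^{d_m}$ over~$\overline\QQ$, with
multidegree~$(\delta_i)$ and projective height~$h(G)$, and
suppose~$\delta_i/\delta_{i+1}\ge C$ for all~$i<m$. If~$G$ has index at
least~$\sigma$ at~$(p_1,\dots,p_m)$ with respect to~$(\delta_i)$, then
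some~$p_i$ lies on an irreducible~$Z\subsetneq\PP^{d_i}$ with
\[
\deg Z\le C\quad\text{and}\quad
\delta_ih(Z)\le C\bigl(\delta_1+\dots+\delta_m+h(G)\bigr).
\]
\end{theorem}

\begin{definition}
A subset of~$\Gamma$ is \emph{sparse} if it lies in at
most~$c^{\,r+\#S}$ translates of proper abelian subvarieties that are
defined over~$K$ and have bounded degree.
\end{definition}

A union of~$c^{\,r+\#S}$ sparse sets is sparse, for a larger~$c$.

\begin{lemma}\label{lem:sparse}
If~$X\subset A$ is an effective divisor of bounded degree,
then~$X\cap\Gamma$ is sparse.
\end{lemma}

\begin{proof}
A subvariety of degree~$\nu$ is cut out by forms of degree~$\nu$. So by
B\'ezout's theorem, any intersection of subvarieties of bounded degree
has boundedly many components, all of bounded degree.

We may assume that~$X$ is irreducible. By Theorem~\ref{thm:GGK}(a), it
suffices to treat the points of~$\Gamma$ in one coset~$Q+B_1\subset X$.
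Let~$Z$ be a component of~$\bigcap_{b\in B_1}(X-b)$ through~$Q$.
Let~$B_2=\bigcap_{z\in Z}(Z-z)$ be its stabilizer, so that
$B_1\subset B_2\ne A$. Let~$B_3$ be the intersection of the conjugates
of~$B_2$ over~$K$. Then~$Z$,~$B_2$ and~$B_3$ have bounded degree. The
difference of two $K$-points of~$Q+B_1$ lies in~$B_3$, so these points
lie in boundedly many translates of the identity component of~$B_3$.
\end{proof}

\section{Denominators and local heights}\label{sec:den}

We first compare the N\'eron model with a projective embedding. No
assumption is made on the type of reduction.

\begin{proposition}\label{prop:neron}
Let~$\bfx$ be an adapted basis defined over~$K$, and let~$H=H(\bfx)$.
There is an $M$-constant~$\beta$, factoring through~$M_K$, such
that~$\int\beta\ll H$ and
\[
\lambda(P;v)\le3\log|\gd(P)|_v^{-1}+\beta(v)
\]
for all finite places~$v$ and all~$P\in(A\setminus D)(K)$.
\end{proposition}

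\begin{proof}
Since~$A$ is smooth, the forms of degree~$\deg A$ that vanish on~$A$
cut it out as a scheme~\cite[Theorem~1]{MumQ}. The reduced echelon
basis of this space of forms is defined over~$K$, and it has
height~$\ll H$ by Lemma~\ref{lem:elim}. The minors of size~$n-g$ of its
Jacobian matrix have no common zero on~$A$.

Consider an affine chart~$z_l=x_l/x_j$ and a set~$z'$ of~$g$ of its
coordinates. These are algebraically dependent on each component
of~$D$. Hence there are polynomials~$G(z')\ne0$ and~$G'(z)$ such that
\begin{equation}\label{eqn:GG}
G(z')=z_0\,G'(z)\quad\text{on~$A$.}
\end{equation}
We choose them of bounded degree and height~$\ll H$, once for each
pair~$(j,z')$.

Now fix~$v$ and~$P$, and let~$\Ocal_v$ be the completed local ring,
with uniformizer~$\varpi$. Choose~$j$ so that~$|x_j(P)|_v$ is maximal.
Then the~$z_l(P)$ are integral and~$\lambda(P;v)=-\log|z_0(P)|_v$.
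Scale each equation of~$A$ to have Gauss norm~$1$. By
Lemma~\ref{lem:null} and Euler's relation, there are~$n-g$
equations~$F$ and a splitting~$z=(z',z'')$ such that
\[
\delta=\det\frac{\partial F}{\partial z''}(P)
\quad\text{satisfies}\quad
\exp(-\gamma(v))\le|\delta|_v\le1,
\]
where~$\gamma$ is independent of~$P$ and~$\int\gamma\ll H$. Substitute
\[
z'=z'(P)+\delta^2u,\qquad z''=z''(P)+\delta w,
\]
and multiply~$F$ by~$\delta^{-2}$ times the adjugate
of~$(\partial F/\partial z'')(P)$. The result is a system
\[
w+(\text{linear in $u$})+(\text{higher order terms})=0
\]
with coefficients in~$\Ocal_v$. A connected neighborhood of the zero
section in the scheme that it defines is smooth over~$\Ocal_v$, and its
generic fiber is an open subscheme of~$A_{K_v}$. So it maps to the
N\'eron model, by the N\'eron mapping property. Its completed local ring
at the closed point of the zero section is~$\Ocal_v[[u]]$.

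Let~$\phi\in\Ocal_v[[u]]$ be the pullback of a local equation
of~$\Dcal$, so that $|\phi(0)|_v=|\gd(P)|_v$. The elements~$z_0$
and~$\phi^3$ generate the same ideal of~$\Ocal_v[[u]][1/\varpi]$. Hence
$z_0=b\phi^3\psi$ with~$b\in K_v^*$ and~$\psi\in\Ocal_v[[u]]^*$.
Writing~$[\,\cdot\,]$ for the Gauss norm in the variables~$u$, we get
\[
|z_0(P)|_v=|b|_v\,|\gd(P)|_v^3\ge[z_0]\,|\gd(P)|_v^3.
\]
For any extension of~$v$ to~$\Kbar$, equation~\eqref{eqn:GG} gives
\[
[z_0]\,|G'|_v\ge\bigl[G(z'(P)+\delta^2u)\bigr]
\ge|\delta|_v^{2\deg G}|G|_v.
\]
Thus~$-\log[z_0]$ is at most an $M$-constant with integral~$\ll H$ that
does not depend on~$P$. Its minimum over the extensions of~$v$ serves
as~$\beta(v)$.
\end{proof}

The least height of an adapted basis over~$K$ can be much larger
than~$h(A,D)$, as happens for twists. The next lemma deals with this.

\begin{lemma}\label{lem:frame}
Let~$H$ be the least height of an adapted basis defined over~$K$.
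If~$P_0,\dots,P_n\in(A\setminus D)(K)$ do not lie in a hyperplane, then
\[
H\ll h(A,D)+\max_l\hhat(P_l).
\]
\end{lemma}

\begin{proof}
There is an adapted basis~$\bfx$, unique up to a scalar, for which the
affine coordinates~$(x_l/x_0)_{l\ge1}$ send~$P_0,\dots,P_n$ to the
origin and the standard basis vectors. We may take it to be defined
over~$K$. Let~$\bfy$ be an adapted basis with~$H(\bfy)\le2h(A,D)$.
Then~$\bfx$ is obtained from~$\bfy$ by a matrix of
height~$\ll1+\max h_\bfy(P_l)$. Now use Lemmas~\ref{lem:elim}
and~\ref{lem:canonical}(c).
\end{proof}

\section{Points of large height}\label{sec:large}

In this section we prove a quantitative form of Faltings's
approximation theorem~\cite[Theorem~2]{Fal}.

\begin{theorem}\label{thm:approx}
Let~$\e>0$. There is a constant~$C=C(g,\Delta,\e)$ such that for every
adapted basis~$\bfx$ defined over~$K$, the
points~$P\in\Gamma\setminus D$ with
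\[
\hhat(P)\ge C\,H(\bfx)\quad\text{and}\quad
\sum_{v\in S}n_v\lambda(P;v)\ge\e\,\hhat(P)
\]
form a sparse set, with constants depending only on~$g,\Delta,\e$.
\end{theorem}

We need inequalities of Vojta and Mumford type. The first is proved by
Faltings's method, with the induction arranged as in~\cite{RemV}. A gap
principle related to the second appears in~\cite{SilW} for surfaces.
Throughout the section,~$\bfx$ is an adapted basis,~$H=H(\bfx)$,
and~$m=g+1$. We take the point~$o$ of Lemma~\ref{lem:canonical} as the
origin, so that~$\hhat(P)=\|P\|^2$.

\subsection{The Vojta inequality}

\begin{proposition}\label{prop:vojta}
Let~$\e>0$. If~$\omega$ is sufficiently large in terms
of~$g,\Delta,\e$, then there are no
points~$P_1,\dots,P_m\in(A\setminus D)(\Kbar)$ satisfying
\[
\|P_1\|^2\ge\omega H,\qquad
\|P_{i+1}\|\ge\omega\|P_i\|,\qquad
\left\|\frac{P_i}{\|P_i\|}-\frac{P_m}{\|P_m\|}\right\|\le\frac1\omega
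\]
for all~$i<m$, together with
\begin{equation}\label{eqn:close}
\int\min_i\frac{\lambda(P_i;v)}{\|P_i\|^2}\ge\e.
\end{equation}
\end{proposition}

We use a power series version of the inverse function theorem that is
uniform over all places; compare~\cite{MS} and~\cite[\S11.4]{BG}.

\begin{lemma}\label{lem:eisenstein}
Let~$\Psi(u,T)$ and~$G(u,T)$ be polynomials of bounded degree in
boundedly many variables. Let~$(u^0,T^0)$ be a zero of~$\Psi$ at
which~$\partial_T\Psi\ne0$, and suppose that all of these data have
height~$\ll H'$, where~$H'\ge1$. Let~$\theta(u)$ be the power series
solution of~$\Psi(u,\theta)=0$ through this point. Then the
coefficients~$c_\alpha$
of~$G(u,\theta)/\partial_T\Psi(u,\theta)$ in powers of~$u-u^0$ satisfy
\[
\log|c_\alpha|_v\le(|\alpha|+1)\kappa(v)
\]
for an $M$-constant~$\kappa$ with~$\int\kappa\ll H'$.
\end{lemma}

\begin{proof}
We may assume that~$(u^0,T^0)=(0,0)$ and~$\partial_T\Psi(0,0)=1$.
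Given~$v$, choose~$b$ with~$|b|_v=|\Psi|_v^{-1}$. Then
$b^{-1}\Psi(b^2u,bT)$ has coefficients of absolute value at most~$1$,
and the coefficient of~$T$ is~$1$. The Taylor coefficients of its
solution, and of the reciprocal of its $T$-derivative along the
solution, are integer polynomials in these coefficients. So they are at
most~$1$ if~$v$ is finite. If~$v$ is archimedean, they are at
most~$c^{|\alpha|}$ by the method of majorants. Undoing the
substitution gives the result.
\end{proof}

\begin{proof}[Proof of Proposition~$\ref{prop:vojta}$]
Suppose that there are such points, with~$\omega\ge4$.
Put~$\Omega=\|P_m\|^2$, let~$s_i$ be an integer nearest
to~$\|P_m\|/\|P_i\|$, and put~$a_i=s_i^2$ and~$H_i=a_1H/a_i$. Then
\begin{equation}\label{eqn:ai}
\begin{gathered}
\Omega/2\le a_i\|P_i\|^2\le2\Omega,\qquad
\|s_iP_i-P_m\|^2\le4\Omega/\omega^2,\\
a_1H\le2\Omega/\omega,\qquad
a_i/a_{i+1}\ge\omega^2/4,\qquad
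H\le H_i\le4\|P_i\|^2/\omega.
\end{gathered}
\end{equation}

\begin{claim}
Let~$\Lambda\ge1$, and let~$X_i\subset A$ be irreducible subvarieties
through~$P_i$ with~$\deg X_i\le\Lambda$ and~$h(X_i)\le\Lambda H_i$.
If~$\omega$ is sufficiently large in terms of~$g,\Delta,\e,\Lambda$,
then for some~$i$ there is an irreducible~$X_i'\subsetneq X_i$
through~$P_i$ with~$\deg X_i'\ll1$ and~$h(X_i')\ll H_i$. The implied
constants depend only on~$g,\Delta,\e,\Lambda$.
\end{claim}

Starting from~$X_i=A$ and applying the claim~$mg+1$ times gives a
contradiction. So it remains to prove the claim. Implied constants will
not depend on~$\omega$, nor on the integer~$k$ introduced below.
Put~$d_i=\dim X_i$ and~$\nu_i=\deg X_i$. For large~$\omega$, the last
inequality in~\eqref{eqn:ai} shows that~$X_i$ is not a point,
so~$d_i\ge1$.

\Step{1}{Local coordinates}
Since~$P_i\notin D$, the form~$x_0$ is non-zero on~$X_i$. Choose~$d_i$
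further linear forms that together with~$x_0$ define a finite
map~$\pi_i\colon X_i\to\PP^{d_i}$, and let~$u_i$ be the tuple of their
quotients by~$x_0$. Choose one more linear form whose
quotient~$\theta_i$ by~$x_0$ generates the function field of~$X_i$
over~$\Kbar(u_i)$. Let~$\Psi_i(u_i,T)$ be the monic minimal polynomial
of~$\theta_i$, which has total degree~$\nu_i$. We may take all of these
of height~$\ll H_i$.

If~$\partial_T\Psi_i(u_i,\theta_i)$ vanishes at~$P_i$, then a component
of its zero locus proves the claim. So we assume that it does not, for
every~$i$. The map from~$X_i\setminus D$ to~$\{\Psi_i=0\}$ is finite
and birational, and the target is smooth at the image of~$P_i$.
Hence~$u_i-u_i(P_i)$ is a system of local parameters at~$P_i$.

Let~$(\theta_{i,j}^*)$ be the basis dual
to~$(\theta_i^j)_{0\le j<\nu_i}$ under the trace. Its members are
polynomials in~$(u_i,\theta_i)$ divided by~$\partial_T\Psi_i$. By
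Lemma~\ref{lem:eisenstein} and~\eqref{eqn:ai}, their Taylor
coefficients at~$P_i$ satisfy
\begin{equation}\label{eqn:taylor}
\log|c_{\alpha_i}|_v\le(|\alpha_i|+1)\kappa_i(v)
\quad\text{with}\quad\int\kappa_i\ll\Omega/a_i.
\end{equation}

\Step{2}{An auxiliary section}
Let~$X=\prod X_i$, with variable point~$(Q_1,\dots,Q_m)$, and
let~$d=\sum d_i$. Let~$L_i$ be the pullback of~$L$ by~$Q_i$, and
for~$i<m$ let~$M_i^\pm$ be its pullback by~$s_iQ_i\pm Q_m$. In additive
notation,~$M_i^++M_i^-=2a_iL_i+2L_m$, and this is an isometry for the
canonical metrics. Put~$\tau=\lceil(4m+2)/\e\rceil$, let~$t\ge1$ be an
integer to be chosen, and let
\[
N=\sum_{i\le m}a_iL_i+t\sum_{i<m}M_i^-.
\]
For an integer~$k$, which will be large in terms of all the other data,
define~$E_i$ by
\[
kN+kt\sum_{i<m}M_i^+=\sum_{i\le m}E_iL_i.
\]
Thus~$tka_i\le E_i\le2mtka_i$.

All the bundles~$L_i$ and~$M_i^-$ are nef. On a fiber
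of~$X\to X_m$, the bundle~$M_i^-$ is numerically~$a_iL_i$.
Since~$a_m=1$ and~$d_m\le g$,
\[
N^d\ge L_m^{d_m}\prod_{i<m}(tM_i^-)^{d_i}
\ge t^{d-g}\prod_ia_i^{d_i}.
\]
Consider the sections of~$kN$ that are monomials of degree~$ka_i$
in~$\bfx(Q_i)$ and of degree~$kt$ in~$\bfx(s_iQ_i-Q_m)$ for each~$i$.
For~$k=1$ they embed~$X$. So for large~$k$ we can select at least
\begin{equation}\label{eqn:unknowns}
\frac1{2\,d!}\,k^dt^{d-g}\prod_ia_i^{d_i}
\end{equation}
of them that are linearly independent. Let~$F$ be a linear combination
of these with unknown coefficients.

For~$\bfl\in\{0,\dots,n\}^{m-1}$, and for~$\bfj=(j_i)$
with~$0\le j_i<\nu_i$, put
\[
w_\bfl=\prod_{i<m}x_{l_i}(s_iQ_i+Q_m)^{kt},\qquad
f_\bfl=\frac{Fw_\bfl}{\prod_ix_0(Q_i)^{E_i}},\qquad
p_{\bfl,\bfj}=\operatorname{Tr}\Bigl(f_\bfl\prod_i\theta_i^{j_i}\Bigr).
\]
The trace is taken for the finite
map~$\prod\pi_i\colon X\to\prod\PP^{d_i}$. So~$p_{\bfl,\bfj}$ is a
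polynomial in~$u=(u_1,\dots,u_m)$ of degree at most~$E_i+j_i$
in~$u_i$, and
\begin{equation}\label{eqn:dual}
f_\bfl=\sum_\bfj p_{\bfl,\bfj}\prod_i\theta_{i,j_i}^*.
\end{equation}
We impose the following linear conditions on~$F$.
\begin{itemize}
\item[$(*)$]
Each monomial occurring in each~$p_{\bfl,\bfj}$ has, for at least
one~$i$, degree at most~$E_i+j_i-\tau ka_i$ in~$u_i$.
\end{itemize}
The number of conditions is
\[
\ll\prod_i(\tau ka_i)(tka_i)^{d_i-1}
=\tau^mk^dt^{d-g-1}\prod_ia_i^{d_i},
\]
with a constant independent of~$t$. We now fix a bounded value of~$t$
that makes this at most half of~\eqref{eqn:unknowns}.

Suppose for the moment that~$F$ is one of the monomials. At a point
of~$X(\CC_v)$ above the unit polydisc~$|u|_v\le1$,
Lemmas~\ref{lem:null} and~\ref{lem:canonical}(b) bound
both~$-\log\|x_0(Q_i)\|_v$ and~$\log|\theta_i|_v$ by an $M$-constant
with integral~$\ll H_i$. Since~$E_iH_i\ll ka_1H$, it follows
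that~$\log|f_\bfl\prod\theta_i^{j_i}|_v$ is bounded there by an
$M$-constant with integral~$\ll ka_1H$. Traces and norms are sums and
products over a fiber, and the coefficients of a polynomial are bounded
by its supremum on the unit polydisc. Hence the matrix of the
system~$(*)$ has height~$\ll ka_1H$.

This matrix is defined over a number field that is independent of~$k$.
By Siegel's lemma~\cite[\S2.9]{BG}, for large~$k$ there is a
solution~$F\ne0$ whose coefficient vector has projective
height~$\ll ka_1H$. By the estimate just given, the same bound holds
for the projective height of the family of all~$p_{\bfl,\bfj}$, and for
that of the norm of each non-zero~$f_\bfl$.

\Step{3}{The index is large}
Let~$P=(P_1,\dots,P_m)$ and choose~$\bfl_0$
with $w_{\bfl_0}(P)\ne0$. Let~$\sigma$ be the index of~$f_{\bfl_0}$
at~$P$ with respect to the weights~$(ka_i)$, and let~$\alpha$ be a
multi-index that attains it. Let~$\xi_\bfl$ be the $\alpha$th Taylor
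coefficient of~$f_\bfl=f_{\bfl_0}w_\bfl/w_{\bfl_0}$. By the minimality
of~$\alpha$, the vector~$\xi=(\xi_\bfl)$ is a non-zero multiple
of~$(w_\bfl(P))$. So its projective height is
\begin{equation}\label{eqn:xilower}
h(\xi)=kt\sum_{i<m}\|s_iP_i+P_m\|^2+O(kH).
\end{equation}

Put~$U_i(v)=\max\{1,|u_i(P_i)|_v\}$. By~$(*)$, every Taylor coefficient
of~$p_{\bfl,\bfj}$ at~$u(P)$ has absolute value at most
\[
c_v^{E_1+\dots+E_m}\,|p_{\bfl,\bfj}|_v
\prod_iU_i^{E_i+\nu_i}\cdot\max_iU_i^{-\tau ka_i},
\]
where~$c_v$ is~$1$ for finite~$v$ and is bounded otherwise. By
Lemma~\ref{lem:null}, $|\log U_i-\lambda(P_i;v)|$ has
integral~$\ll H_i$. Therefore~\eqref{eqn:close} and~\eqref{eqn:ai} give
\[
\int\log U_i=\|P_i\|^2+O(H_i),\qquad
\int\min_ia_i\log U_i\ge\frac{\e\Omega}2-O(a_1H).
\]
We apply Leibniz's rule to~\eqref{eqn:dual} and use~\eqref{eqn:taylor}.
Since~$\sum|\alpha_i|/a_i=k\sigma$, we obtain
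\begin{equation}\label{eqn:xiupper}
h(\xi)\le\sum_iE_i\|P_i\|^2-\frac{\tau\e k\Omega}2
+O\bigl(\sigma k\Omega+ka_1H+\Omega\bigr).
\end{equation}
By the parallelogram law,
\[
\sum_iE_i\|P_i\|^2=k\sum_ia_i\|P_i\|^2
+kt\sum_{i<m}\bigl(\|s_iP_i+P_m\|^2+\|s_iP_i-P_m\|^2\bigr).
\]
Comparing~\eqref{eqn:xilower} with~\eqref{eqn:xiupper}, dividing
by~$k\Omega$ and using~\eqref{eqn:ai}, we find that
\[
2m+1\le\frac{\tau\e}2\le2m+O\Bigl(\sigma+\frac1\omega+\frac1k\Bigr).
\]
Hence~$\sigma\gg1$ when~$\omega$ and~$k$ are large.

\Step{4}{The product theorem}
The norm of~$f_{\bfl_0}$ defines a non-zero form~$G$
on~$\prod\PP^{d_i}$ of multidegree~$\delta_i=\nu_1\cdots\nu_mE_i$ and
projective height~$\ll ka_1H$. It is divisible by~$f_{\bfl_0}$ in the
local ring at~$P$. So its index at~$(\pi_i(P_i))$ with respect
to~$(\delta_i)$ is~$\gg1$. Also~$\delta_i/\delta_{i+1}\gg\omega^2$. For
large~$\omega$, Theorem~\ref{thm:product} gives an index~$i$ and a
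subvariety~$Z\subsetneq\PP^{d_i}$ through~$\pi_i(P_i)$, of bounded
degree, with~$h(Z)\ll ka_1H/\delta_i\ll H_i$. A component
of~$\pi_i^{-1}(Z)$ through~$P_i$ is the required~$X_i'$.
\end{proof}

\subsection{The Mumford inequality}

\begin{proposition}\label{prop:mumford}
There is a form~$G$ of bounded multidegree, not identically zero
on~$A^g$, such that
\[
\int\min_i\lambda(P_i;v)\ll\sum_{i<m}\|P_i-P_m\|^2+H
\]
for all~$P_1,\dots,P_m\in(A\setminus D)(\Kbar)$ with
$G(P_1-P_m,\dots,P_g-P_m)\ne0$.
\end{proposition}

\begin{proof}
The image of~$D^m$ under~$(Q_i)\mapsto(Q_i-Q_m)_{i<m}$ has bounded
degree, and its dimension is at most~$(g+1)(g-1)<g^2$. So there is a
form~$G$, of bounded degree~$\nu$ in each of its~$g$ arguments and of
height~$\ll H$, that vanishes on this image but not on~$A^g$. By
Lemma~\ref{lem:canonical}(a), each product
\[
G_\bfl=G(Q_1-Q_m,\dots,Q_g-Q_m)\prod_{i<m}x_{l_i}(Q_i+Q_m)^\nu
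\]
is given by a form on~$A^m$ of bounded multidegree and height~$\ll H$.
It vanishes on the common zeros of~$x_0(Q_1),\dots,x_0(Q_m)$. The
Nullstellensatz and Lemma~\ref{lem:elim}, applied on each affine chart,
give a bounded~$N$ and an $M$-constant~$\gamma$
with~$\int\gamma\ll H$ such that
\[
N\log\|G_\bfl(P_1,\dots,P_m)\|_v\le-\min_i\lambda(P_i;v)+\gamma(v).
\]
Take the maximum over~$\bfl$ and use Lemma~\ref{lem:canonical}(b). This
gives the same inequality, with a larger~$\gamma$,
for~$G(P_1-P_m,\dots,P_g-P_m)$. If this value is non-zero, then the
integral of the logarithm of its canonical norm
is~$-\nu\sum\|P_i-P_m\|^2$.
\end{proof}

\subsection{Counting the solutions}

\begin{proof}[Proof of Theorem~$\ref{thm:approx}$]
Let~$s=\#S$. For each solution~$P$ there are integers~$b_v\ge0$ such
that
\[
\sum_{v\in S}b_v=s\quad\text{and}\quad
n_v\lambda(P;v)\ge\frac{\e b_v}{2s}\|P\|^2\quad\text{for~$v\in S$.}
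\]
There are at most~$4^s$ such tuples, so we may fix one. Any~$m$ of the
corresponding solutions satisfy~\eqref{eqn:close} with~$\e/2$ in place
of~$\e$. Let~$\omega$ be given by Proposition~\ref{prop:vojta}
for~$\e/2$, and take~$C\ge\omega$.

With origin~$o$, the solutions span a Euclidean space of dimension at
most~$r+1$. Its unit sphere is covered by~$c^{r+1}$ sets of diameter at
most~$1/\omega$, so we may assume that all the directions~$P/\|P\|$ lie
in one of them. By Proposition~\ref{prop:vojta}, the norms~$\|P\|$ then
lie in at most~$g$ intervals~$[b,\omega b)$ with~$b^2\ge CH$.

Fix one such interval and a small~$\delta>0$. The remaining solutions
fall into~$c^{r+1}$ sets~$\Sigma$ of diameter at most~$\delta b$.
For~$P_1,\dots,P_m\in\Sigma$ we have
\[
\int\min_i\lambda(P_i;v)\ge\frac{\e b^2}2,\qquad
\sum_{i<m}\|P_i-P_m\|^2+H\le\Bigl(g\delta^2+\frac1C\Bigr)b^2.
\]
If~$\delta$ is small and~$C$ is large, Proposition~\ref{prop:mumford}
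shows that~$G$ vanishes on~$(\Sigma-P_m)^g$, for any
fixed~$P_m\in\Sigma$. Substitute points of~$\Sigma-P_m$ for the
arguments of~$G$, one at a time, for as long as the result can be kept
non-zero. When this is no longer possible, a general choice of the
later arguments gives a form in the next argument that vanishes
on~$\Sigma-P_m$ but not on~$A$. So~$\Sigma$ lies on a divisor of
bounded degree, and Lemma~\ref{lem:sparse} applies.
\end{proof}

\section{Integral points in a small ball}\label{sec:small}

We now turn to points whose height is comparable to that of the
embedding, or smaller.

\begin{definition}
Let~$Y$ be a component of~$D$ and let~$P_0\in A(\Kbar)$. We
write~$\mu(Y,P_0)$ for the infimum of the numbers~$\mu$ such
that~$\{Q\in Y(\Kbar):\|Q-P_0\|^2\le\mu\}$ is Zariski dense in~$Y$.
\end{definition}

\begin{proposition}\label{prop:ball}
Let~$R\ge1$ and~$0<\e\le1$. There are~$\delta>0$ and~$C$, depending
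only on~$g,\Delta,R,\e$, with the following property. Suppose
that\textup:
\begin{itemize}
\item
$\bfx$ is an adapted basis with~$H=H(\bfx)\ge C$\textup;
\item
$\beta$ is an $M$-constant with~$\int\beta\le RH$\textup;
\item
$P_0\in A(\Kbar)$, and~$\mu(Y,P_0)\ge\e H$ for some component~$Y$
of~$D$.
\end{itemize}
Then the set~$\Sigma$ of points~$P\in(A\setminus D)(\Kbar)$ with
\[
\|P-P_0\|^2\le\delta H\quad\text{and}\quad
\int\max\bigl\{0,\lambda(P;v)-\beta(v)\bigr\}\le\delta H
\]
lies on an effective divisor of degree at most~$C$.
\end{proposition}

The point is that~$R$ may be arbitrarily large compared with~$\e$. We
evaluate an interpolation determinant on a space of sections with poles
of relative order~$\eta$ along~$D$. The height of~$Y$ yields a gain of
order~$\e\eta$, while the poles cost only~$R\eta^2$. In particular, we
need no information on how the points are distributed at the places of
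bad reduction.

For a finite family~$\Fcal$ of vectors spanning a $\Kbar$-vector
space~$W$ of dimension~$w$, put
\[
h(\Fcal)=\int\log\max_{f_1,\dots,f_w\in\Fcal}
\bigl|\det(f_1,\dots,f_w)\bigr|_v.
\]
The determinants are taken in a fixed basis of~$W$, and the choice does
not matter by the product formula. If~$\Fcal'$ is a subfamily,
then~$h(\Fcal')\le h(\Fcal)$, since all bases drawn from~$\Fcal'$ can
be completed by the same elements of~$\Fcal$. By the duality of
Pl\"ucker coordinates,~$h(\Fcal)$ is the height of the space of linear
relations among the members of~$\Fcal$.

\begin{proof}[Proof of Proposition~$\ref{prop:ball}$]
We use integers~$q,k\ge1$ and a number~$0<\eta\le1$, with~$1/\eta$ an
integer dividing~$k$. They are chosen in Step~4. We put
\[
p=kq^2,\qquad J=\eta p.
\]
In this proof, implied constants depend only on~$g$ and~$\Delta$. We
write~$C'$ for constants that may also depend on~$q$ and~$k$.

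\Step{1}{A hypersurface of large height}
Choose a finite map~$\pi\colon A\to\PP^g$ given by linear forms of
height~$\ll H$, and define
\[
\f=(\f_0:\dots:\f_g)\colon A\to\PP^g,\qquad
\f(P)=\pi\bigl(o+q(P-P_0)\bigr).
\]
The bundle~$\Lcal=\f^*\Ocal(1)$ is numerically equivalent to~$q^2L$.
By Lemmas~\ref{lem:null} and~\ref{lem:canonical}(c),
\begin{equation}\label{eqn:hphi}
h(\f(P))=q^2\|P-P_0\|^2+O(H),
\end{equation}
and the error term does not grow with~$q$.

Let~$\Phi$ be an irreducible equation of the hypersurface~$\f(Y)$.
Let~$y$ be its degree and~$h(\Phi)$ its projective height, and
let~$\rho$ be the degree of~$Y\to\f(Y)$. Then
\begin{equation}\label{eqn:rhoy}
\rho y=\Lcal^{g-1}\cdot Y\ge q^{2g-2}.
\end{equation}
Consider a line joining two points whose coordinates are roots of
unity. The restriction of~$\Phi$ to it has height at
most~$h(\Phi)+O(y)$. So the line meets~$\f(Y)$ in a point of height at
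most~$h(\Phi)/y+O(1)$. Such lines are Zariski dense among all lines,
and a general line avoids any given proper closed subset of~$\f(Y)$.
Hence the points so obtained are dense in~$\f(Y)$, and their preimages
are dense in~$Y$. By~\eqref{eqn:hphi} and the hypothesis on~$Y$,
\begin{equation}\label{eqn:hPhi}
h(\Phi)\ge\tfrac12yq^2\e H
\end{equation}
provided that~$q^2\e$ is sufficiently large.

\Step{2}{A filtration by order of pole}
Put~$z_l=x_l/x_0$ for~$1\le l\le n$. Let~$V_i$ be the space of sections
of~$\Lcal^k$ over~$A\setminus D$ spanned by the monomials
\[
z^\alpha\f^\gamma\quad\text{with~$|\alpha|\le i$ and~$|\gamma|=k$.}
\]
Multiplication by~$x_0^J$ embeds~$V_J$
in~$H^0(A,\Lcal^k\otimes L^J)$. So by Riemann--Roch,
\[
N:=\dim V_J\le(n+1)(p+J)^g.
\]
Let~$i_0=\deg\f=q^{2g}L^g$, and assume that~$k$ is large enough
that~$J>i_0$. The~$z_l$ generate the function field of~$A$, so the
monomials of degree at most~$i_0$ in them contain a basis of this field
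over the function field of~$\PP^g$. Hence
\[
\dim V_{i_0}\ge i_0\binom{k+g}g\ge(n+1)p^g.
\]
Writing~$w_i=\dim V_i/V_{i-1}$, we conclude that
\begin{equation}\label{eqn:dims}
N\ll p^g\quad\text{and}\quad\sum_{i_0<i\le J}w_i\ll\eta p^g.
\end{equation}

For~$i_0<i\le J$, let~$\Fcal_i$ be the family of classes
in~$V_i/V_{i-1}$ of the monomials with~$|\alpha|=i$. We claim that
\begin{equation}\label{eqn:hFi}
h(\Fcal_i)\ge\bigl(\rho k^g/g!-w_i\bigr)h(\Phi)-C'.
\end{equation}
To see this, choose~$l$ so that~$x_l$ does not vanish identically
on~$Y$. The functions~$z_{l'}/z_l$ generate the function field of~$Y$,
and~$\rho\le i_0<i$. So there are monomials~$\zeta_1,\dots,\zeta_\rho$
of degree~$i$ in~$z$ such that the functions~$\zeta_a/z_l^i$ on~$Y$ are
linearly independent over the function field of~$\f(Y)$.

Let~$\Rcal$ be the space of relations among the
classes~$\zeta_a\f^\gamma$. It consists of the tuples of
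forms~$(G_1,\dots,G_\rho)$ of degree~$k$ with
\[
\zeta_1G_1(\f)+\dots+\zeta_\rho G_\rho(\f)\in V_{i-1},
\]
and its dimension is at least~$\rho\binom{k+g}g-w_i$. Elements
of~$z_l^{-i}V_{i-1}$ vanish along~$Y$. Dividing a relation by~$z_l^i$
and restricting to~$Y$ therefore shows that~$\Phi$ divides every~$G_a$.
Thus~$\Rcal=\Phi\Rcal'$ for some space~$\Rcal'$ of tuples of forms.

At a finite place, multiplication by~$\Phi$ multiplies all norms
by~$|\Phi|_v$, by Gauss's lemma. So it multiplies the norm of the
Pl\"ucker vector of~$\Rcal'$ by~$|\Phi|_v^{\dim\Rcal}$. At an
archimedean place the same holds up to a factor~$C'$, by Gelfond's
inequality. Since the height of~$\Rcal'$ is non-negative, the height
of~$\Rcal$ is at least~$(\dim\Rcal)h(\Phi)-C'$. It is also at
most~$h(\Fcal_i)$, which proves~\eqref{eqn:hFi}.

We sum~\eqref{eqn:hFi} over~$i$. For~$k$ large in terms of~$q$
and~$\eta$, we have
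\[
(J-i_0)\frac{\rho k^g}{g!}-N\ge\frac{J\rho k^g}{2\,g!},
\]
since~$J=\eta q^2k$ and~$N\ll q^{2g}k^g$. Together
with~\eqref{eqn:rhoy} and~\eqref{eqn:hPhi}, this gives
\begin{equation}\label{eqn:gain}
\sum_{i_0<i\le J}h(\Fcal_i)\ge\frac{\e\eta}{4\,g!}\,p^{g+1}H-C'.
\end{equation}

\Step{3}{The interpolation determinant}
Suppose that no non-zero element of~$V_J$ vanishes on~$\Sigma$. Then
there are points~$P_1,\dots,P_N\in\Sigma$ at which evaluation is
injective on~$V_J$. Fix coordinate vectors for the~$\f(P_b)$. Fix a
basis of~$V_{i_0}$ that consists of monomials, and extend it to~$V_J$
by lifting a basis of each~$V_i/V_{i-1}$. Let~$\Theta\ne0$ be the
determinant of the values of this basis at the~$P_b$.

Given~$v$, choose for each~$i$ a basis of~$V_i/V_{i-1}$ from~$\Fcal_i$
whose determinant~$\Theta_{i,v}$ has the largest possible $v$-adic
absolute value. The corresponding monomials, together with the basis
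of~$V_{i_0}$, form another basis of~$V_J$. The change of basis is block
triangular, so the determinant of the values of the new basis
is~$\Theta\prod_i\Theta_{i,v}$. Its entries satisfy
\begin{multline*}
\log\bigl|(z^\alpha\f^\gamma)(P_b)\bigr|_v\le|\alpha|\,\beta(v)\\
+J\max\bigl\{0,\lambda(P_b;v)-\beta(v)\bigr\}+k\log|\f(P_b)|_v.
\end{multline*}
The sum of~$|\alpha|$ over the new basis is at
most~$i_0N+J\sum w_i$. We expand the determinant and integrate
over~$v$. By the product formula for~$\Theta$ and by~\eqref{eqn:hphi},
\begin{align*}
\sum_{i_0<i\le J}h(\Fcal_i)
&\le\Bigl(i_0N+J\sum w_i\Bigr)RH+NJ\delta H\\
&\qquad+Nk\bigl(q^2\delta H+O(H)\bigr)+\log N!.
\end{align*}
In view of~\eqref{eqn:dims}, this gives
\begin{equation}\label{eqn:cost}
\sum_{i_0<i\le J}h(\Fcal_i)\ll
\Bigl(\frac{Ri_0}p+R\eta^2+\delta+\frac1{q^2}\Bigr)p^{g+1}H+C'.
\end{equation}

\Step{4}{Choice of parameters}
Comparing~\eqref{eqn:gain} and~\eqref{eqn:cost}, we obtain
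\[
\e\eta\ll R\eta^2+\delta+\frac1{q^2}+\frac{Ri_0}{kq^2}+\frac{C'}H.
\]
Choose~$\eta$ small compared with~$\e/R$. Then choose~$\delta$
and~$1/q^2$ small compared with~$\e\eta$, then~$k$ large, and
finally~$C$ large. Since~$H\ge C$, the inequality is then false. So
some non-zero section of~$\Lcal^k\otimes L^J$ vanishes on~$\Sigma$. Its
divisor has degree~$(p+J)L^g$, which is bounded.
\end{proof}

\section{The height of the divisor}\label{sec:height}

For a component~$Y$ of~$D$, let~$B_Y$ be the identity component of its
stabilizer and let~$A_Y=A/B_Y$. We call~$Y$ \emph{elliptic}
if~$\dim A_Y=1$. In that case~$Y$ is a translate of~$B_Y$, and we
write~$j_Y$ for the $j$-invariant of~$A_Y$.

The image~$Y'$ of~$Y$ in~$A_Y$ is a divisor with finite stabilizer, so
it is ample. Effective divisors on~$A$ are nef. Hence~$D$ has at
most~$\Delta$ components, and with~$g'=\dim A_Y$,
\[
(Y')^{g'}\,(D^{g-g'}\cdot B_Y)=Y^{g'}\cdot D^{g-g'}\le\Delta.
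\]
So~$Y'$ and~$B_Y$ have bounded degree. For the same reason, the
quadratic canonical height of~$\Ocal(Y')$ at the image of a
point~$z\in A(\Kbar)$ is at most~$\|z\|^2/3$.

\begin{proposition}\label{prop:height}
For every~$P_0\in A(\Kbar)$,
\[
h(A,D)+\hhat(P_0)\ll1+\max_Y\mu(Y,P_0)+\max_{\text{$Y$ elliptic}}h(j_Y),
\]
where an empty maximum is~$0$.
\end{proposition}

\begin{proof}
Let~$\Omega$ be the right-hand side. We first show
that~$\hF(A)\ll\Omega$.

If~$Y$ is elliptic, then~$\hF(A_Y)\ll1+h(j_Y)$. If not, then~$Y'$ is a
divisor of positive dimension with finite stabilizer. It is not a
translate of an abelian subvariety, so~$Y'-Y'$ generates~$A_Y$.
Theorem~\ref{thm:GGK}(b), applied to the image of~$Y-P_0$,
gives~$\hF(A_Y)\ll\mu(Y,P_0)$.

The product polarization on~$\prod_YA_Y$ pulls back to the ample
divisor~$\sum Y$ on~$A$, whose degree is bounded. So the
map~$A\to\prod A_Y$ has a finite kernel of bounded order and an image
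of bounded degree. If~$A''$ is the orthogonal complement of the image,
then~$A\times A''\to\prod A_Y$ is an isogeny of bounded degree. The
Faltings height is additive on products and is bounded below in terms
of the dimension. It changes by a bounded amount under an isogeny of
bounded degree. Hence~$\hF(A)\ll\sum_Y\hF(A_Y)\ll\Omega$.

By Lemma~\ref{lem:faltings}, there is now a basis~$\bfy$
with~$H(\bfy)\ll\Omega$. We use it to embed~$A$, and we take the origin
given by Lemma~\ref{lem:canonical}. Each~$Y-P_0$ contains a dense set
of points with~$h_\bfy\ll\Omega$. A bounded number of these points
determine the space of forms of degree~$\deg Y$ vanishing on~$Y-P_0$,
and so they determine~$Y-P_0$. Lemma~\ref{lem:elim}
gives~$h(Y-P_0)\ll\Omega$.

Consider the pairs consisting of a point~$Q\in A$ and a hyperplane that
cuts out the translate by~$Q$ of the cycle~$3(D-P_0)$. In terms of Chow
forms this is a first-order condition. It has finitely many solutions,
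since~$L$ is ample. One of them consists of~$P_0$ and the hyperplane
that cuts out~$3D$. By Lemma~\ref{lem:elim}, both have
height~$\ll\Omega$. Thus~$\hhat(P_0)\ll\Omega$, and completing the
equation of the hyperplane to a basis gives~$h(A,D)\ll\Omega$.
\end{proof}

For elliptic components we use the pigeonhole argument
of~\cite{SilL}.

\begin{lemma}\label{lem:elliptic}
Let~$E$ be an elliptic curve over a number field~$F$, with
invariant~$j$ and with canonical height~$\hhat_E$ relative to~$(O)$.
Let~$\nu$ be the number of places of~$F$ that are archimedean or at
which~$j$ is non-integral. Then~$E(F)$ is a union of~$6^\nu$ sets such
that distinct points~$P,P'$ in the same set satisfy
\[
\hhat_E(P-P')\ge\tfrac1{72}h(j)-O(1),
\]
with an absolute implied constant.
\end{lemma}

\begin{proof}
We write~$\hhat_E$ as a sum of N\'eron
functions~\cite[Chapter~VI]{SilAT}. These are non-negative at the
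finite places where~$j$ is integral. At each of the other~$\nu$ places,
write~$E(\CC_v)=\CC_v^*/q^\ZZ$ with~$\log|q|_v^{-1}=\log^+|j|_v$, and
let~$\alpha_v(u)=\log|u|_v/\log|q|_v\in\RR/\ZZ$. The N\'eron function
is at least~$\frac12B_2(\alpha_v)\log|q|_v^{-1}$, where~$B_2$ is the
periodic second Bernoulli polynomial. At archimedean places, both
formulas hold up to~$O(1)$. Divide each circle~$\RR/\ZZ$ into six equal
arcs, and note that~$B_2(\alpha)\ge1/36$ for~$|\alpha|\le1/6$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proof}

\begin{proof}[Proof of Theorem~$\ref{thm:den}$]
Enlarging~$S$ only decreases~$\den_S$, so we may assume
that~$S_A\subset S$. Let~$s=\#S$. Let~$\bfx$ be an adapted basis
over~$K$ of least height~$H$. By Lemma~\ref{lem:faltings} we
have~$\hF(A)\ll H$. So it suffices to show that
\[
\Sigma=\bigl\{P\in\Gamma\setminus D:
\den_S(P)\le\e\bigl(\hhat(P)+H\bigr)\bigr\}
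\]
is sparse for some~$0<\e\le1/12$ depending only on~$g$ and~$\Delta$.
Proposition~\ref{prop:neron} gives~$\beta$ with~$\int\beta\ll H$ and
\begin{equation}\label{eqn:outsideS}
\sum_{v\notin S}n_v\max\bigl\{0,\lambda(P;v)-\beta(v)\bigr\}
\le3\den_S(P).
\end{equation}

\Step{1}{Large points}
For~$P\in\Sigma$, Lemma~\ref{lem:canonical}(c) and~\eqref{eqn:outsideS}
give
\[
\sum_{v\in S}n_v\lambda(P;v)\ge\tfrac34\hhat(P)-O(H).
\]
By Theorem~\ref{thm:approx}, there is a constant~$C_1$, independent
of~$\e$, such that the points of~$\Sigma$ with~$\hhat(P)\ge C_1H$ form
a sparse set. We discard them. The remaining points
satisfy~$h_\bfx(P)\ll H$.

\Step{2}{Very small points}
By Lemma~\ref{lem:frame}, there is a constant~$C_2$ such that the
points with~$h(A,D)+\hhat(P)\le H/C_2$ lie in a hyperplane. They form a
sparse set by Lemma~\ref{lem:sparse}, and we discard them as well.

\Step{3}{The remaining points, when $H$ is large}
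Suppose that~$H$ exceeds a constant~$C_3$. By
Proposition~\ref{prop:height}, there is a constant~$0<\e_0\le1$ such
that for each remaining point~$P_0$, some component~$Y$ of~$D$
satisfies one of the following:
\begin{enumerate}
\item[(i)] $\mu(Y,P_0)\ge\e_0H$;
\item[(ii)] $Y$ is elliptic and~$h(j_Y)\ge\e_0H$.
\end{enumerate}

To each remaining point~$P$ we attach the integers
\[
b_v=\bigl\lceil s\,n_v\lambda(P;v)/H\bigr\rceil\quad\text{for~$v\in S$.}
\]
Their sum is~$\ll s$, so there are at most~$c^s$ possible tuples, and
we may fix one. Redefine~$\beta$ on~$S$ by~$n_v\beta(v)=b_vH/s$.
Then~$\lambda(P;v)\le\beta(v)$ for~$v\in S$, and~$\int\beta\le RH$ for
a bounded~$R\ge1$.

Let~$\delta$ and~$C$ be given by Proposition~\ref{prop:ball} for~$R$
and~$\e_0$. We may assume that~$\delta\le\e_0/600$ and~$C_3\ge C$. We
choose~$\e$ so that $3\e(C_1+1)\le\delta$. Then~\eqref{eqn:outsideS}
gives
\[
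\int\max\bigl\{0,\lambda(P;v)-\beta(v)\bigr\}\le\delta H.
\]
The remaining points lie in a ball of radius~$\sqrt{C_1H}$ in a
Euclidean space of dimension at most~$r+1$. So they are covered
by~$c^{r+1}$ balls of radius~$\sqrt{\delta H}$, each centered at a
remaining point~$P_0$.

In case~(i), Proposition~\ref{prop:ball} and Lemma~\ref{lem:sparse}
show that the points in the ball about~$P_0$ form a sparse set.

In case~(ii), the map~$A\to A_Y$ is defined over a field~$F$
with $[F:K]\le\Delta$. The curve~$A_Y$ is isogenous to an elliptic
curve in~$A_\Kbar$, so~$j_Y$ is integral outside~$S$. The difference of
the images of two points of the ball has canonical height at
most~$4\delta H\le h(j_Y)/150$. If~$C_3$ is large, then
Lemma~\ref{lem:elliptic} shows that the ball has at
most~$6^{\Delta s}$ images. Each fiber is a divisor of bounded degree,
so the points in the ball again form a sparse set.

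\Step{4}{The remaining points, when $H$ is bounded}
Now suppose that~$H\le C_3$. The affine coordinates of the remaining
points are elements of~$K$ whose height is at most a bounded
number~$h_0$. Let~$d=[K:\QQ]$ and fix an embedding~$K\subset\CC$. By
Liouville's inequality, such elements have absolute value at
most~$\exp(dh_0)$, and their mutual distances are at
least~$2^{-d}\exp(-2dh_0)$. So there are at most~$c^d$ of them.
Since~$d\le2s$, there are at most~$c^s$ remaining points.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{thm:main}$]
We use induction on~$g$. By Theorem~\ref{thm:den}, it suffices to count
the $S$-integral points of~$\Gamma$ in one translate~$P_1+B$.
Here~$B\ne A$ is an abelian subvariety over~$K$ of bounded degree, and
we may take~$P_1$ to be an $S$-integral point of~$\Gamma$. If~$B=0$,
there is one point. Otherwise, since~$P_1\notin D$, the pullback of~$D$
by
\[
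B\longrightarrow A,\qquad z\longmapsto z+P_1,
\]
is an effective ample divisor~$D_B$ of bounded degree. This map extends
to the N\'eron models. The preimage of~$\Dcal$ is closed and
contains~$D_B$, so it contains the closure of~$D_B$. Hence if~$z+P_1$
is $S$-integral for~$(A,D)$, then~$z$ is $S$-integral for~$(B,D_B)$.
The group~$\Gamma\cap B(K)$ has rank at most~$r$, and~$S_B\subset S_A$.
The induction hypothesis completes the proof.
\end{proof}

Corollary~\ref{cor:main} is the case~$S_A=\emptyset$, with~$\Gamma$
equal to~$A(K)$ or to its torsion subgroup.

\begin{remark}
The set~$S_A$ enters only in case~(ii) of Step~3. Suppose that Lang's
height conjecture holds for elliptic curves, in the
form~$\hhat_E(P)\ge c(d)h(j_E)$ for non-torsion points over fields of
degree at most~$d$. Then for small~$\delta$, the images in case~(ii)
differ by torsion points, and Merel's theorem~\cite{Mer} bounds their
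number. So this conjecture, for elliptic curves alone, implies the
bound~$c(g,\Delta,[K:\QQ])^{\,r+\#S}$ for all abelian varieties.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AM}
D.~Abramovich and K.~Matsuki, Uniformity of stably integral points on
principally polarized abelian varieties of dimension~$\le2$,
\emph{Israel J. Math.} 121 (2001), 351--380.

\bibitem{Amo}
C.~Amoyal, Lang conjecture on the number of integral points for some
families of elliptic curves, arXiv:2612.06353.

\bibitem{BIR}
M.~Baker, S.~Ih and R.~Rumely, A finiteness property of torsion points,
\emph{Algebra Number Theory} 2 (2008), 217--248.

\bibitem{BG}
E.~Bombieri and W.~Gubler, \emph{Heights in Diophantine Geometry},
Cambridge University Press, 2006.

\bibitem{CLT}
W.-C.~Chi, K.~F.~Lai and K.-S.~Tan, Integer points on elliptic curves,
\emph{Pacific J. Math.} 222 (2005), 237--252.

\bibitem{dJLaS}
R.~de~Jong, J.~Laga and F.~Shokrieh, On logarithmic equidistribution of
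torsion points on abelian varieties, arXiv:2611.35871.

\bibitem{dJLS}
R.~de~Jong, N.~Looper and F.~Shokrieh, Integral torsion points on
abelian varieties over function fields, arXiv:2601.19757.

\bibitem{DGH}
V.~Dimitrov, Z.~Gao and P.~Habegger, Uniformity in Mordell--Lang for
curves, \emph{Ann. of Math.} 194 (2021), 237--298.

\bibitem{Eve}
J.-H.~Evertse, An explicit version of Faltings' Product Theorem and an
improvement of Roth's lemma, \emph{Acta Arith.} 73 (1995), 215--248.

\bibitem{Fal}
G.~Faltings, Diophantine approximation on abelian varieties,
\emph{Ann. of Math.} 133 (1991), 549--576.

\bibitem{FC}
G.~Faltings and C.-L.~Chai, \emph{Degeneration of Abelian Varieties},
Springer, 1990.

\bibitem{GGK}
Z.~Gao, T.~Ge and L.~K\"uhne, The uniform Mordell--Lang conjecture,
arXiv:2105.15085.

\bibitem{GG}
Z.~Gao and K.~Gu, Uniformity in rational torsion and small points on
abelian varieties, arXiv:2608.22285.

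\bibitem{HS}
M.~Hindry and J.~H.~Silverman, The canonical height and integral points
on elliptic curves, \emph{Invent. Math.} 93 (1988), 419--450.

\bibitem{Koi}
S.~Koizumi, Theta relations and projective normality of abelian
varieties, \emph{Amer. J. Math.} 98 (1976), 865--889.

\bibitem{Kuh}
L.~K\"uhne, Equidistribution in families of abelian varieties and
uniformity, arXiv:2101.10272.

\bibitem{Lang}
S.~Lang, \emph{Elliptic Curves: Diophantine Analysis}, Springer, 1978.

\bibitem{MS}
Y.~Matsuzawa and J.~H.~Silverman, The distribution relation and inverse
function theorem in arithmetic geometry, \emph{J. Number Theory} 226
(2021), 307--357.

\bibitem{Mer}
L.~Merel, Bornes pour la torsion des courbes elliptiques sur les corps
de nombres, \emph{Invent. Math.} 124 (1996), 437--449.

\bibitem{MumAV}
D.~Mumford, \emph{Abelian Varieties}, Oxford University Press, 1970.

\bibitem{MumQ}
D.~Mumford, Varieties defined by quadratic equations, in
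\emph{Questions on Algebraic Varieties} (C.I.M.E., Varenna, 1969),
Cremonese, 1970, 29--100.

\bibitem{RemD}
G.~R\'emond, D\'ecompte dans une conjecture de Lang,
\emph{Invent. Math.} 142 (2000), 513--545.

\bibitem{RemV}
G.~R\'emond, In\'egalit\'e de Vojta en dimension sup\'erieure,
\emph{Ann. Scuola Norm. Sup. Pisa} 29 (2000), 101--151.

\bibitem{SilL}
J.~H.~Silverman, Lower bound for the canonical height on elliptic
curves, \emph{Duke Math. J.} 48 (1981), 633--648.

\bibitem{SilD}
J.~H.~Silverman, Arithmetic distance functions and height functions in
Diophantine geometry, \emph{Math. Ann.} 279 (1987), 193--216.

\bibitem{SilW}
J.~H.~Silverman, Integral points on abelian surfaces are widely spaced,
\emph{Compositio Math.} 61 (1987), 253--266.

\bibitem{SilQ}
J.~H.~Silverman, A quantitative version of Siegel's theorem: integral
points on elliptic curves and Catalan curves,
\emph{J. Reine Angew. Math.} 378 (1987), 60--100.

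\bibitem{SilAT}
J.~H.~Silverman, \emph{Advanced Topics in the Arithmetic of Elliptic
Curves}, Springer, 1994.

\end{thebibliography}

\end{document}
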